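# Optimal super-resolution of complex point sources in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donoho showed in 1992 that the stability of super-resolution is governed by the Rayleigh index $r$, the number of sources that may crowd together. His estimator is an exhaustive search. Efficient methods with comparable guarantees have been known for positive sources and for well-separated sources, and the general case has remained open.

We solve it with one semidefinite program. For complex sources at arbitrary positions, in any fixed dimension, the program amplifies noise by at most $C^r\,\mathrm{SRF}^{2r-1}$, where SRF is the super-resolution factor. Every estimator amplifies noise by at least $c^r\,\mathrm{SRF}^{2r-1}$. The constants do not depend on the bandwidth or the number of sources, and no minimum separation or minimum amplitude is assumed. In dimension one the result holds at every density below the identifiability threshold, and the program is optimal at each individual support. We also recover positions and amplitudes at the minimax rates.

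## 1. Introduction

### 1.1 The problem

Let $\mu=\sum_{x\in S}a_x\delta_x$ be a finitely supported complex measure on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. Put $e_x(t)=e^{-2\pi \mathrm i\,t\cdot x}$, so that $\hat\mu=\sum_x a_xe_x$. Distances on $\mathbb Z^d$ and $\mathbb T^d$ are taken in the maximum norm $|\cdot|$.

Let $F_L$ be the Fejér kernel, with $\hat F_L(t)=\prod_j(1-|t_j|/(L+1))_+$. For $p\in\{1,2,\infty\}$ put
$$\|u\|_{p,L}=(L+1)^{-d(1-1/p)}\|u\|_{L^p(\mathbb T^d)} .$$
With this normalization a unit source seen at bandwidth $L$ has size $\|F_L\|_{p,L}\asymp1$.

We observe
$$y(t)=\hat\mu(t)+\hat z(t)\quad(|t|\le n),\qquad \|z\|_{p,n}\le\varepsilon, \tag{1}$$
where $\varepsilon>0$ is known and $z$ is otherwise arbitrary. We want an estimate $g$ of $\hat\mu$ up to a frequency $N\ge n$. The **super-resolution factor** is $R=N/n$. The error is $\mathcal E_p(g-\hat\mu)$, where
$$\mathcal E_p(h)=\Big\|\sum_t\hat F_N(t)h(t)e^{2\pi \mathrm i\,t\cdot x}\Big\|_{p,N}.$$
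For $p=1$ this is the loss used in [5, 17].

As in [17, 18], we call $S$ **Rayleigh regular**, and write $S\in\mathcal R(n,r,\kappa)$, if $S=S_1\cup\dots\cup S_r$ with each $S_j$ being $(\kappa r/n)$-separated. Points of different $S_j$ may be arbitrarily close. The set need not split into separated clusters, and it may have on the order of $n^d$ points.

### 1.2 Previous results

*Intractable estimators.* For sources on a one-dimensional grid, $p=2$ and $\kappa>2$, Donoho [8] bounded the minimax noise amplification above by $C(r)R^{2r+1}$ and below by $c(r)R^{2r-1}$. The exponent $2r-1$ was later established for sparse and clustered grid models [3, 6, 14], most recently in higher dimensions [7]. Batenkov, Goldman and Yomdin [4] found the minimax rates for positions and amplitudes in a cluster off the grid. The estimators in these minimax theorems are combinatorial or nonconvex.

*Convex methods.* Candès and Fernandez-Granda [5] proved the bound $CR^2\varepsilon$ for $p=1$, $r=1$ and $\kappa=2$. For positive sources on a grid, Morgenshtern and Candès [18] obtained the exponent $2r$. Morgenshtern [17] extended this to arbitrarily fine grids. His bound is $r^{2r+4}C^{r+1}R^{2r}\varepsilon$, for $p=d=1$, $\kappa=1.87$, and positive sources at least $2/N$ apart.

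*Algebraic methods.* Gradient-MUSIC is optimal for well-separated sources [9]. Prony's method has the optimal order when the bandwidth and the number of sources are fixed, and a decimated variant has been proposed for large bandwidth [13]. For $k$ sources in separated clumps of size at most $r$ on $\mathbb T$, with minimum separation $\Delta$, ESPRIT was analysed in [15] and recently by Huang and Liu [12, Theorem 2.1]. In our normalization, with $p=\infty$, their bound on the position error is
$$C(r)\,k^2\,(n\Delta)^{-(2r-2)}\,\varepsilon/\min|a_x| .$$

The conclusion of [17] states the remaining problem, which goes back to [8]: find an efficient algorithm with near-optimal worst-case error for Rayleigh-regular *complex* sources.

### 1.3 The estimator

Let $Q_L=\{0,\dots,L\}^d$, $B=Q_n$ and $b=|B|$. For a sequence $h$ and $s\in\mathbb Z^d$, define the Toeplitz block
$$T_s(h)=b^{-1}\,[h(s+i-j)]_{i,j\in B}.$$
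The matrix $Y=T_0(y)$ is determined by the data. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{S_p}$ for the Schatten norm.

The unknowns are a sequence $g$ on $\{|t|\le N+n\}$ and $b\times b$ matrices $K_s$ for $|s|\le N$, with $K_0=I$. We minimize the convex function
$$\lambda(g,K)=\max_{|s|\le N}\ \max\Big\{\|K_s\|,\ \varepsilon^{-1}\|T_s(g)-YK_s\|_{S_p}\Big\}. \tag{2}$$
In words, every window of the extrapolated spectrum must be close to a bounded linear combination of the observed windows.

**Throughout, $g$ comes from any pair $(g,K)$ whose value is at most twice the minimum.** Problem (2) is a semidefinite program. Such a pair can be computed with a number of operations polynomial in $N^d$ and $\log(2+\|y\|_\infty/\varepsilon)$; see Section 2. The program is not told $r$, $\kappa$ or the number of sources.

### 1.4 Results

Let $\kappa_d$ be the constant in Ingham's inequality (9) below; in particular $\kappa_1=1$. Fix $\kappa>\kappa_d$. The positive constants $c,C,n_0$ depend only on $d$ and $\kappa$, and $c,C$ may change from line to line. In Theorems 1, 3 and 4 we assume $n\ge n_0r$.

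**Theorem 1 (the minimax rate in polynomial time).** *Let $p\in\{2,\infty\}$ with $d$ arbitrary, or let $p=d=1$.*

*(a) For every complex measure with support in $\mathcal R(n,r,\kappa)$ and all data satisfying (1),*
$$\mathcal E_p(g-\hat\mu)\le C^rR^{2r-1}\varepsilon . \tag{3}$$
*In the single case $p=r=1$ there is an extra factor $\log(2R)$.*

*(b) Every estimator has error at least $c^rR^{2r-1}\varepsilon$ for some positive measure with $r$ atoms and some admissible noise.*

*(c) If $p=2$ and the sources lie on the grid $N^{-1}\mathbb Z^d$, both bounds also hold for the $\ell^2$ error of the amplitude vector. The estimate is the inverse DFT of $g|_{Q_{N-1}}$.*

Part (c) solves Donoho's problem in its periodic form. For $d=1$ the condition $\kappa>1$ cannot be replaced by any $\kappa<1$, because then even noiseless data fail to determine $\mu$ (Section 5).

Theorem 1 rests on a bound that assumes nothing about the support. Let $V(S)=\operatorname{span}\{e_x:x\in S\}$ and $\|v\|_E^2=\sum_{t\in E}|v(t)|^2$. For $0\le m\le n$, let $\Lambda_m=\Lambda_m(S)$ be the least number in $[1,\infty]$ such that
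$$\|v\|_{u+B}\le\Lambda_m\|v\|_{Q_{n-m}}\qquad(v\in V(S),\ |u|\le N). \tag{4}$$
Thus $\Lambda_0$ is the condition number of extrapolation when the support is *known*.

**Theorem 2 (oracle inequality).** *For every $d$, every finite $S$, every $p\in\{1,2,\infty\}$ and every $1\le m\le n$,*
$$\max_{|s|\le N}\|T_s(g-\hat\mu)\|_{S_p}\le14\,\lceil N/m\rceil\,\Lambda_0(S)\Lambda_m(S)\,\varepsilon. \tag{5}$$

Roughly, not knowing the support squares the condition number and costs one more factor of $R$. In dimension one this is the true price at every regular support.

**Theorem 3 (optimality at each support).** *Let $d=1$, $p\in\{2,\infty\}$ and $\emptyset\ne S\in\mathcal R(n,r,\kappa)$.*

*(a) If $\mu$ is supported in a translate of $S$, then $\mathcal E_p(g-\hat\mu)\le C^rR\,\Lambda_0(S)^2\varepsilon$.*

*(b) Let $\rho>0$ be sufficiently small. Every estimator, even one that knows $S$ and $\rho$, has error at least $c^rR\,\Lambda_0(S)^2\varepsilon$ for some admissible noise and some measure supported in $S$ or in $S+\rho$.*

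**Theorem 4 (positions and amplitudes).** *There is $C_*=C_*(d,\kappa)$ with the following property. Let $S\in\mathcal R(n,r,\kappa)$ consist of $k$ points that are $\Delta$-separated, where $k$ and $\Delta\le1/n$ are known. Suppose that $\|T_0(y-\hat\mu)\|\le\varepsilon$ and*
$$\eta:=C_*^r\,(n\Delta)^{-(2r-1)}\varepsilon\le\min_x|a_x| .$$
*Then one can compute $k$ pairs $(\tilde x,\tilde a_x)$, one for each $x\in S$, with*
$$|\tilde x-x|\le\Delta\,\eta/|a_x|,\qquad|\tilde a_x-a_x|\le\eta .$$
*The number of operations is polynomial in $\Delta^{-d}$ and $\log(2+\|y\|_\infty/\varepsilon)$.*

The noise hypothesis holds whenever $|y(t)-\hat\mu(t)|\le\varepsilon$ for all $|t|\le n$. The bounds have the orders shown in [4] to be minimax for clustered sources. The position bound improves on that of [12] by a factor of order $k^2n$, needs no clump structure, and holds in every dimension. Up to constants, our noise condition holds whenever the bound of [12] is smaller than $\Delta$.

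### 1.5 Sources of the ideas

Fitting a bounded filter to the data by convex programming is the idea of Juditsky, Nemirovski and their coauthors [11], who use it for denoising and short-range prediction. Spectral extrapolation with annihilating filters is used in imaging [19]. The induction in Section 4 removes frequencies by filtering, in the manner of Haraux [10], one separated class at a time as in [18]. In dimension one, Proposition 7 is a quantitative discrete relative of the generalized Ingham inequalities of [1, 2]. Section 8 applies MUSIC to the extrapolated spectrum, in the spirit of [9].

## 2. Toeplitz blocks

Put $T^L(h)=(L+1)^{-d}[h(i-j)]_{i,j\in Q_L}$, so that $T^n=T_0$. Let $\phi_x=\phi_x^L$ be the unit vector $(L+1)^{-d/2}e_x|_{Q_L}$. Direct computation gives
$$\begin{gathered}T^L(\hat\nu)=\int\phi_x\phi_x^*\,d\nu(x),\qquad (L+1)^d\!\int\phi_x\phi_x^*\,dx=I,\\ (L+1)^d\langle T^L(h)\phi_x,\phi_x\rangle=\sum_t\hat F_L(t)h(t)e^{2\pi\mathrm i\,t\cdot x}.\end{gathered} \tag{6}$$

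**Lemma 5.** *(a) $\|T_0(\hat z)\|_{S_p}\le\|z\|_{p,n}$.*

*(b) Let $p\in\{2,\infty\}$ and suppose $\|T_s(h)\|_{S_p}\le\eta$ for all $|s|\le N$. Then $\mathcal E_p(h)\le2^d\eta$. More precisely, $\sum_{|t|\le N}|h(t)|^2\le4^d(N+1)^d\eta^2$ if $p=2$, and $\|T^N(h)\|\le2^d\eta$ if $p=\infty$.*

*Proof.* (a) For $p=1$ use the first identity in (6). For $p=\infty$ use the first two identities and Cauchy–Schwarz. For $p=2$ note that each $\hat z(t)$ occurs at most $b$ times in the matrix.

(b) Let $p=2$ and $|t|\le N$. At least $2^{-d}b^2$ pairs $(i,j)\in B^2$ satisfy $|t-i+j|\le N$, since it suffices that no coordinate of $i-j$ has sign opposite to that of $t$. Hence
$$2^{-d}\sum_{|t|\le N}|h(t)|^2\le\sum_{|s|\le N}\|T_s(h)\|_{S_2}^2\le(2N+1)^d\eta^2 .$$

Let $p=\infty$ and $q=\lceil(N+1)/(n+1)\rceil$. Then $(N+1)^dT^N(h)$ is a submatrix of a $q^d\times q^d$ block matrix whose blocks have the form $bT_s(h)$ with $|s|\le N$. Its norm is at most $q^db\eta\le2^d(N+1)^d\eta$. Finally, $\mathcal E_\infty(h)\le\|T^N(h)\|$ by (6). ∎

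All our upper bounds use the noise only through $\|T_0(\hat z)\|_{S_p}\le\varepsilon$.

**Running time.** Rescale so that $\varepsilon=1$, and put $\lambda_0=\max(1,\|Y\|_{S_p})$. Setting all unknowns to zero gives the value $\lambda_0$. So a minimizer satisfies $\|K_s\|\le\lambda_0$ and $\|T_s(g)\|\le2\lambda_0^2$. The objective has $\mathrm{poly}(N^d)$ variables and Lipschitz constant $\mathrm{poly}(N^d)\lambda_0$. Its values and subgradients come from singular value decompositions. The minimum is at least $\|K_0\|=1$, so additive accuracy $1$ suffices. The ellipsoid method attains this in $\mathrm{poly}(N^d,\log 2\lambda_0)$ operations.

## 3. The oracle inequality

If $H$ is a function on a subset of $\mathbb Z^d$ whose values are row vectors, let $H[E]$ be the matrix with rows $H(t)$, $t\in E$. Call $H$ an **$S$-signal** if each of its components belongs to $V(S)$.

Suppose a linear map $\Gamma$ from $V(S)$ to a Euclidean space satisfies $\|\Gamma v\|\le A\|v\|_E$. Then $\Gamma v=X(v|_E)$ for a matrix $X$ with $\|X\|\le A$. Applying $\Gamma$ to each component, we get
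$$\|\Gamma H\|_{S_p}\le A\,\|H[E]\|_{S_p}\quad\text{for every $S$-signal }H. \tag{7}$$

The space $V(S)$ is translation invariant. Its restrictions to all windows $u+Q_L$ are therefore the same subspace of $\mathbb C^{Q_L}$. The next lemma controls a sequence that is close to this subspace on each window separately.

**Lemma 6 (gluing).** *Let $1\le m\le L$, $J\ge1$ and $|s|\le Jm$. Suppose that $A\ge1$ and*
$$\|v\|_{u+Q_L}\le A\|v\|_{Q_{L-m}}\qquad(v\in V(S),\ |u|\le|s|).$$
*Let $P$ be the orthogonal projection onto $V(S)|_{Q_L}$, and let $P^\perp=I-P$. Let $s_l$ be $s$ with each coordinate clipped to $[-lm,lm]$. Then every $H$ satisfies*
$$\|H[s+Q_L]\|_{S_p}\le2A\Big(\|H[Q_L]\|_{S_p}+\sum_{l=1}^J\|P^\perp H[s_l+Q_L]\|_{S_p}\Big).$$

*Proof.* Put $D_l=\|P^\perp H[s_l+Q_L]\|_{S_p}$. For $0\le l\le J$ choose an $S$-signal $v_l$ with $v_l[s_l+Q_L]=PH[s_l+Q_L]$.

Let $u_l$ be the coordinatewise maximum of $s_{l-1}$ and $s_l$. The cube $u_l+Q_{L-m}$ lies in both $s_{l-1}+Q_L$ and $s_l+Q_L$. Comparing both signals with $H$ there gives
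$$\|(v_l-v_{l-1})[u_l+Q_{L-m}]\|_{S_p}\le D_l+D_{l-1}.$$
Since $|s-u_l|\le|s|$, translation invariance and (7) give
$$\|(v_l-v_{l-1})[s+Q_L]\|_{S_p}\le A(D_l+D_{l-1}).$$
Likewise $\|v_0[s+Q_L]\|_{S_p}\le A\|H[Q_L]\|_{S_p}$. Now write
$$H=(H-v_J)+v_0+\sum_{l=1}^J(v_l-v_{l-1})$$
on $s+Q_L=s_J+Q_L$. Add the bounds and use $D_0\le\|H[Q_L]\|_{S_p}$. ∎

**Proof of Theorem 2.** Assume $\Lambda_m<\infty$. Put $f=\hat\mu$ and $Z=T_0(\hat z)$, so that $Y=T_0(f)+Z$.

Row $i$ of $bT_s(f)$ lists the values of $f(i+\cdot)\in V(S)$ on $s-B$. Row $i$ of $bT_0(f)$ lists the values of the same sequence on $-B$, which is a translate of $B$. By (4) there are matrices $K_s^\circ$, with $K_0^\circ=I$, such that
$$T_s(f)=T_0(f)K_s^\circ,\qquad\|K_s^\circ\|\le\Lambda_0 .$$
Then $T_s(f)-YK_s^\circ=-ZK_s^\circ$, so $\lambda(f,K^\circ)\le\Lambda_0$. The computed pair therefore has $\lambda(g,K)\le2\Lambda_0$.

Let $h=g-f$, and let $P$ project onto $V(S)|_B$. The columns of every $T_s(f)$ lie in the range of $P$. Hence
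$$P^\perp T_s(h)=P^\perp\big(T_s(g)-YK_s\big)+P^\perp ZK_s .$$
Also $T_0(h)=(T_0(g)-Y)+Z$. It follows that
$$\|P^\perp T_s(h)\|_{S_p}\le4\Lambda_0\varepsilon\quad(|s|\le N),\qquad\|T_0(h)\|_{S_p}\le3\Lambda_0\varepsilon . \tag{8}$$

Apply Lemma 6 with $L=n$, $A=\Lambda_m$, $J=\lceil N/m\rceil$ and $H(t)=b^{-1}(h(t-j))_{j\in B}$. Since $H[s+B]=T_s(h)$, we obtain
$$\|T_s(h)\|_{S_p}\le2\Lambda_m(3+4J)\Lambda_0\varepsilon\le14J\Lambda_0\Lambda_m\varepsilon. \qquad∎$$

## 4. Growth of exponential sums with regular frequencies

We use Ingham's inequality in the following form. There is $\kappa_d\ge1$ such that the following holds for each $\kappa'>\kappa_d$. If $X$ is $\Delta$-separated, $\Delta\le1$ and $L\Delta\ge\kappa'$, then
$$\Big\|\sum_{x\in X}\alpha_xe_x\Big\|_{u+Q_L}^2\asymp L^d\sum_{x\in X}|\alpha_x|^2\qquad(u\in\mathbb Z^d), \tag{9}$$
with constants depending only on $d$ and $\kappa'$.

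For $d=1$, Montgomery and Vaughan [16] bound the left side above and below by $(L+1\pm\Delta^{-1})\sum|\alpha_x|^2$. So $\kappa_1=1$.

For general $d$ and $\omega\in C_c^\infty(\mathbb R^d)$, Poisson summation and Schur's test give
$$\sum_t\omega(t/L)\Big|\sum_x\alpha_xe_x(t)\Big|^2=L^d\Big(\int\omega+O_\omega\big((L\Delta)^{-d-1}\big)\Big)\sum_x|\alpha_x|^2 .$$
Take for $\omega$ a minorant with positive integral, and then a majorant, of $1_{[0,1]^d}$. This proves (9) for large $\kappa_d$.

Fix $\delta\in(0,1/\kappa]$ with $(1-3\delta)\kappa>\kappa_d$. **From now on $m=\lfloor\delta n\rfloor$ and $n_0=\max(1/\delta,28)$.**

**Proposition 7.** *If $S\in\mathcal R(n,r,\kappa)$ and $n\ge r/\delta$, then*
$$\|v\|_{u+B}\le C^r(1+|u|/n)^{r-1}\|v\|_{Q_{n-m}}\qquad(v\in V(S),\ u\in\mathbb Z^d). \tag{10}$$

*Proof.* Put $L=\lfloor(1-\delta)n/r\rfloor$ and $m'=\lfloor\delta n/r\rfloor\ge1$. Then $rL\le n-m$ and $L-m'\ge(1-3\delta)n/r$. By (9) there is $A=A(d,\kappa)\ge1$ such that
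$$\|v\|_{u+Q_L}\le A\|v\|_{Q_{L-m'}}\qquad(v\in V(S_j),\ u\in\mathbb Z^d,\ 1\le j\le r).$$
Define
$$[v]_{j,u}^2=\sum_{t_1,\dots,t_j\in Q_L}|v(u+t_1+\dots+t_j)|^2 .$$
We claim that for $v\in V(S_1\cup\dots\cup S_j)$, $J\ge1$ and $|u|\le Jm'$,
$$[v]_{j,u}\le(2A)^j\binom{J+j-1}{j-1}[v]_{j,0}. \tag{11}$$

The case $j=1$ has just been shown. Let $j\ge2$, and let $P$ project onto $V(S_j)|_{Q_L}$. For $\alpha\in Q_L$ put
$$v_\alpha(t)=\sum_{i\in Q_L}P^\perp_{\alpha i}\,v(t+i).$$
This filter maps each exponential to a multiple of itself and annihilates those from $S_j$. Hence $v_\alpha\in V(S_1\cup\dots\cup S_{j-1})$.

Let $H(t)=(v(t+t_1+\dots+t_{j-1}))_{t_1,\dots,t_{j-1}\in Q_L}$. For every $s$,
$$\|H[s+Q_L]\|_{S_2}=[v]_{j,s},\qquad\|P^\perp H[s+Q_L]\|_{S_2}^2=\sum_\alpha[v_\alpha]_{j-1,s}^2 .$$
In particular $\sum_\alpha[v_\alpha]^2_{j-1,0}\le[v]_{j,0}^2$. For $|s|\le lm'$, the induction hypothesis now gives
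$$\|P^\perp H[s+Q_L]\|_{S_2}\le(2A)^{j-1}\binom{l+j-2}{j-2}[v]_{j,0}.$$
Apply Lemma 6 to $S_j$ with step $m'$. Since $\sum_{l=0}^J\binom{l+j-2}{j-2}=\binom{J+j-1}{j-1}$, this proves (11).

To pass to unweighted norms, note that
$$[v]_{r,0}^2\le|Q_L|^{r-1}\|v\|_{Q_{n-m}}^2,\qquad|Q_L|^r\|v\|_{u+B}^2\le\sum_{|u'-u|\le n}[v]_{r,u'}^2 .$$
Use (11) with $J=\lceil(|u|+n)/m'\rceil\le Cr(1+|u|/n)$. We have $(2n+1)^d/|Q_L|\le(Cr)^d$ and
$$\binom{J+r-1}{r-1}\le\frac{(J+r)^{r-1}}{(r-1)!}\le C^r(1+|u|/n)^{r-1}.$$
This gives (10). ∎

## 5. The minimax bounds

**Upper bounds for $p=2,\infty$.** Proposition 7 gives $\Lambda_0\le C^rR^{r-1}$. With $u=0$ it also gives $\Lambda_m\le C^r\Lambda_0$. Since $\lceil N/m\rceil\le CR$, Theorem 2 yields
$$\max_{|s|\le N}\|T_s(g-\hat\mu)\|_{S_p}\le C^rR\,\Lambda_0^2\,\varepsilon\le C^rR^{2r-1}\varepsilon. \tag{12}$$
Lemma 5(b) now proves Theorem 1(a) for these $p$. It also proves Theorem 3(a), because translating $S$ does not change $\Lambda_0$.

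On the grid, Parseval's identity shows that the $\ell^2$ error of the amplitudes equals $N^{-d/2}\|g-\hat\mu\|_{Q_{N-1}}$. Lemma 5(b) bounds this too, which gives the upper bound in Theorem 1(c).

**Lower bounds.** We use the usual two-point argument. Suppose $\hat\mu_1-\hat\mu_0=\hat z$ on $\{|t|\le n\}$, with $\|z\|_{p,n}\le\varepsilon$. Then $y=\hat\mu_1$ is admissible for both measures. So any estimator has error at least $\frac12\mathcal E_p(\hat\mu_1-\hat\mu_0)$ on one of them.

Following [8], take a finite difference:
$$\nu=\sum_{l=0}^{2r-1}(-1)^l\binom{2r-1}{l}\delta_{(l/N,0,\dots,0)},\qquad\hat\nu(t)=(1-e^{-2\pi\mathrm i\,t_1/N})^{2r-1}.$$
Its positive and negative parts each have $r$ atoms on the grid, so their supports are Rayleigh regular.

Let $W$ be the $d$-fold tensor power of the one-dimensional kernel $2F_{2n+1}-F_n$. Then $\hat W=1$ on $\{|t|\le n\}$ and $\|W\|_{p,n}\le C$. Bernstein's inequality gives
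$$\|W*\nu\|_{p,n}\le C\big(2\pi(2n+1)/N\big)^{2r-1}\le C^rR^{-(2r-1)}.$$

On the other hand, $|\hat F_N\hat\nu|\ge2^{-d}$ at the points with $|t|\le N/2$ and $t_1\ge N/6$. There are at least $cN^d$ such points. Hence $\mathcal E_1(\hat\nu)\ge c$ and $\mathcal E_2(\hat\nu)\ge c$. Since $\mathcal E_2^2\le\mathcal E_1\mathcal E_\infty$ and $\mathcal E_1(\hat\nu)\le4^r$, we also have $\mathcal E_\infty(\hat\nu)\ge c^r$. The amplitude vector of $\nu$ has $\ell^2$ norm at least $1$. Multiplying $\nu$ by $c^rR^{2r-1}\varepsilon$ proves the lower bounds in Theorem 1(b) and (c).

**The density threshold.** Let $d=1$ and $\kappa<1$. Choose a multiple $M$ of $r$ with $n<M\le n+r$. For large $n$, the set $M^{-1}\mathbb Z/\mathbb Z$ lies in $\mathcal R(n,r,\kappa)$. Its counting measure and all translates of that measure have the same Fourier coefficients for $|t|\le n$.

## 6. The $L^1$ bound

In this section $p=d=1$ and $S\in\mathcal R(n,r,\kappa)$. Summing (5) over blocks would give the exponent $2r$. To obtain $2r-1$ we show that elements of $V(S)$ cannot concentrate on a short window inside a long one.

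**Lemma 8.** *For $w\in V(S)$ and integers $M\ge n$,*
$$\|w\|_B\le Cr\sqrt{n/M}\,\|w\|_{[-M,n+M]}.$$

*Proof.* Put $L=\lfloor M/r\rfloor$. Let $P_j$ project onto the span of $\{\phi_x^L:x\in S_j\}$, and put $\Psi_j(\xi)=\|P_j\phi_\xi^L\|^2$. This is a trigonometric polynomial of degree at most $L$. It takes values in $[0,1]$ and equals $1$ on $S_j$. By the lower bound in (9),
$$\Psi_j(\xi)\le C\sum_{x\in S_j}|\langle\phi^L_\xi,\phi^L_x\rangle|^2=\frac C{L+1}\sum_{x\in S_j}F_L(\xi-x).$$
The polynomial $\Psi=1-\prod_j(1-\Psi_j)$ has degree at most $M$, equals $1$ on $S$, and satisfies $\Psi^2\le\sum_j\Psi_j$.

Let $q(x)=\sum_{t\in B}q_te^{-2\pi\mathrm i\,tx}$ with $\|q\|_{L^2}=1$. The dual of the upper bound in (9) gives $\sum_{x\in S_j}|q(x+\xi)|^2\le Cn$ for every $\xi$. Integrating against $F_L(\xi)$ and summing over $j$, we get $\|q\Psi\|_{L^2}^2\le Cr^2n/M$.

Write $w=\hat\nu$ with $\nu$ supported on $S$. Then
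$$\Big|\sum_{t\in B}q_tw(t)\Big|=\Big|\int q\Psi\,d\nu\Big|\le\|q\Psi\|_{L^2}\|w\|_{[-M,n+M]}.$$
Take the supremum over $q$. ∎

Let $\gamma$ be a sequence supported in $[-N,N]$ whose symbol $\sum_t\gamma(t)e^{2\pi\mathrm i\,tx}$ is bounded by $1$. For $E\subset\mathbb Z$ define
$$(\Gamma_Ev)(j)=\sum_{t\in E}\gamma(t-j)v(t)\qquad(j\in B).$$
By Parseval's identity, $\|\Gamma_Ev\|_B\le\|v\|_E$ for every sequence $v$. Put $\Sigma=\sum_{0\le i\le\log_2(2R)}2^{i(r-1)}$.

**Lemma 9.** *Let $|s|\le N$, and let $E$ be $[s,\infty)$ or $(-\infty,s)$. Then*
$$\|\Gamma_Ev\|_B\le C^r\,\Sigma\,\|v\|_{s+Q_{n-m}}\qquad(v\in V(S)).$$

*Proof.* Take a smooth dyadic partition of unity
$$1=\tau(t/n)+\sum_{M=n,2n,4n,\dots}\big(\beta(t/M)+\beta(-t/M)\big),$$
where $\tau$ vanishes outside $[-2,2]$ and $\beta$ vanishes outside $(1,4)$. Multiply $\gamma(t)$ by these functions evaluated at $t-s$. This splits $\gamma$ into pieces $\gamma_0$ and $\gamma_M^\pm$, and only those with $M<2N$ can be nonzero. By Fourier inversion, their symbols are bounded by $\|\hat\tau\|_{L^1(\mathbb R)}$ or $\|\hat\beta\|_{L^1(\mathbb R)}$.

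The piece $\gamma_0$ contributes at most $C\|v\|_{s+[-2n,3n]}$. By (10), this is at most $C^r\|v\|_{s+Q_{n-m}}$.

Let $j\in B$. If $\gamma_M^+(t-j)\ne0$ then $t>s$, and if $\gamma_M^-(t-j)\ne0$ then $t<s$. So each remaining piece contributes either zero or the full convolution
$$w(j)=\sum_t\gamma_M^\pm(t)v(t+j),$$
which belongs to $V(S)$. Lemma 8, Parseval's identity and (10) give
$$\|w\|_B\le Cr\sqrt{n/M}\,\|v\|_{s+[-5M,6M]}\le C^r(M/n)^{r-1}\|v\|_{s+Q_{n-m}}.$$
In the last step we covered the interval by $O(M/n)$ translates of $B$. Now sum over $M$. ∎

**Proof of Theorem 1(a) for $p=1$.** Let $h$, $H$ and $P$ be as in the proof of Theorem 2. By duality it suffices to bound $|\sum_t\gamma(t)h(t)|$ for $\gamma(t)=\hat F_N(t)\hat\varphi(-t)$ with $\|\varphi\|_\infty\le1$. Such a $\gamma$ has symbol bounded by $1$.

Put $I=[-N,N+n]$. For $j\in B$, the term $\gamma(t-j)$ vanishes when $t\notin I$. Therefore $\Gamma_E=\Gamma_{E\cap I}$, and
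$$\sum_t\gamma(t)h(t)=\operatorname{tr}(\Gamma_IH).$$

Let $J=\lceil N/m\rceil$. For $|l|\le J$ let $s_l$ be $lm$ clipped to $[-N,N]$. Partition $I$ into $I_l=[s_l,s_{l+1})$ for $l<J$ and $I_J=[N,N+n]$. Then $I_l\subset s_l+B$. Choose $S$-signals $v_l$ with $v_l[s_l+B]=PH[s_l+B]$. On $I$ we have
$$H=\sum_l1_{I_l}(H-v_l)+v_0+\sum_{l=1}^J1_{[s_l,\infty)}(v_l-v_{l-1})-\sum_{l=1-J}^{0}1_{(-\infty,s_l)}(v_l-v_{l-1}).$$

By (8), each of the matrices
$$(H-v_l)[I_l],\qquad v_0[B],\qquad (v_l-v_{l-1})[s_l+Q_{n-m}]$$
has $S_1$ norm at most $8\Lambda_0\varepsilon$. Apply $\Gamma_I$ to the decomposition of $H$. On the first sum, use that $\Gamma_{I_l}$ is a contraction. On the other terms use Lemma 9 and (7), splitting $v_0$ at $0$. This gives
$$\mathcal E_1(h)\le\sup_\gamma\|\Gamma_IH\|_{S_1}\le C^rJ\,\Sigma\,\Lambda_0\,\varepsilon\le C^rR^r\,\Sigma\,\varepsilon .$$
Finally, $\Sigma\le2^rR^{r-1}$ if $r\ge2$, and $\Sigma\le C\log(2R)$ if $r=1$. ∎

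## 7. Optimality at each support

We prove Theorem 3(b). The plan is to find a sum of at most $r$ exponentials that grows by a factor comparable to $\Lambda_0$, and then to square its generating function.

**Step 1: reduction to $r$ points.** Let $q=r+1$ and $\ell=1/\lceil2n/r\rceil$, so that $r/(3n)\le\ell\le r/(2n)$. Let $\omega$ be the convolution of $q$ uniform probability densities on $[-\ell/(2q),\ell/(2q)]$. If $\|\varphi\|_\infty\le3$ and $\psi=\varphi*\omega$, then $\|\psi^{(q)}\|_\infty\le3(2q/\ell)^q\le3(12n)^q$. We claim that
$$\|\hat\psi*v\|_{u+B}\le C^r\|v\|_{u+B}\qquad(v\in V(S),\ u\in\mathbb Z). \tag{13}$$
Note that $\hat\psi*e_x=\psi(x)e_x$.

By translation invariance we may take $u=0$. Consider the block $[\hat\psi(i-j)]$ with $i\in B$ and $j\in l(n+1)+B$. Its norm is at most $\|\psi\|_\infty\le3$. For $|l|\ge2$, the block is unchanged if we subtract from $\psi$ a trigonometric polynomial of degree $D=(|l|-1)(n+1)$. The Jackson–Favard inequality provides such a polynomial within uniform distance $2(2\pi(D+1))^{-q}\|\psi^{(q)}\|_\infty$ of $\psi$. So for every $l$ the block has norm at most $C^r(1+|l|)^{-r-1}$. By (10),
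$$\|v\|_{l(n+1)+B}\le C^r(1+|l|)^{r-1}\|v\|_B.$$
Summing over $l$ proves (13).

Partition $\mathbb T$ into arcs $I_\alpha$ of length $\ell$. Put $\chi_\alpha=1_{I_\alpha}*\omega$ and $\psi_\alpha=1_{3I_\alpha}*\omega$, where $3I_\alpha$ is the concentric arc of length $3\ell$. Then $\sum_\alpha\chi_\alpha=1$ and $\psi_\alpha\chi_\alpha=\chi_\alpha$. Each $\chi_\alpha$ is supported in an arc of length $2\ell<\kappa r/n$, which contains at most $r$ points of $S$.

Choose $v\ne0$ and $|u|\le N$ attaining $\Lambda_0$ in (4). Put $v_\alpha=\hat\chi_\alpha*v$. With independent random signs $\xi_\alpha$, let $v^\xi=\sum_\alpha\xi_\alpha v_\alpha$. Then
$$v=\mathbb E\Big[\Big(\sum_\alpha\xi_\alpha\hat\psi_\alpha\Big)*v^\xi\Big].$$
Two applications of (13) give
$$\sum_\alpha\|v_\alpha\|_B^2=\mathbb E\|v^\xi\|_B^2\le C^r\|v\|_B^2,\qquad\|v\|_{u+B}^2\le C^r\,\mathbb E\|v^\xi\|_{u+B}^2=C^r\sum_\alpha\|v_\alpha\|_{u+B}^2 .$$
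So a multiple $w$ of some $v_\alpha$ has at most $r$ terms and satisfies
$$\|w\|_B=\sqrt n,\qquad\|w\|_{u+B}\ge c^r\Lambda_0\sqrt n. \tag{14}$$

**Step 2: a Turán-type inequality.** Let $v$ be a linear combination of at most $2r$ exponentials $e_x$, or a pointwise limit of such combinations. Let $I$ be an interval of $L+1$ integers, with $L\ge14r$. Then
$$|v(t)|\le C^r\big(1+\operatorname{dist}(t,I)/L\big)^{2r}L^{-1/2}\|v\|_I . \tag{15}$$

Indeed, let $v\in V(X)$ with $|X|\le2r$. The projection onto $V(X)|_{Q_L}$ has trace at most $2r$, so some diagonal entry, say at $i$, is at most $2r/(L+1)$. By translation invariance,
$$|v(t)|^2\le\frac{2r}{L+1}\|v\|_{t-i+Q_L}^2 .$$
As a union of singletons, $X$ belongs to $\mathcal R(L,2r,2)$. Proposition 7 with $\kappa=2$ and $\delta=1/7$ now gives (15), which passes to pointwise limits.

Since $N\ge28r$, (14) and (15) imply
$$\|w\|_{[N/2,N]}^2\ge c^rN\Lambda_0^2. \tag{16}$$

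**Step 3: squaring.** For $t\ge0$ put
$$h(t)=\frac1n\sum_{j=0}^tw(j)w(t-j).$$
Summing geometric series shows that $h(t)=\sum_x(\alpha_x+\beta_xt)e_x(t)$, where $x$ runs over the frequencies of $w$. Use this formula to extend $h$ to $\mathbb Z$. Put $A_x=\beta_x/(-2\pi\mathrm i\rho)$ and
$$\mu_1=\sum_xA_x\delta_{x+\rho},\qquad\mu_0=\sum_x(A_x-\alpha_x)\delta_x .$$
These measures are supported in $S+\rho$ and in $S$, and $\hat\mu_1-\hat\mu_0\to h$ pointwise as $\rho\to0$. In particular (15) applies to $h$.

By Cauchy–Schwarz, $|h|\le1$ on $B$. Hence $|h|\le C^r$ on $[-n,n]$, and
$$\Big\|\sum_{|t|\le n}h(t)e^{2\pi\mathrm i\,tx}\Big\|_{p,n}\le C^r\qquad(p=2,\infty). \tag{17}$$

Next let $\vartheta=e^{-r/N}$ and $\mathcal W(\zeta)=\sum_{t\ge0}w(t)\vartheta^t\zeta^t$ for $|\zeta|=1$. The Hankel operator $[w(i+j)\vartheta^{i+j}]_{i,j\ge0}$ has rank at most $r$ and norm at most $\|\mathcal W\|_\infty$. Computing its Hilbert–Schmidt norm and using (16), we get
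$$r\|\mathcal W\|_\infty^2\ge\sum_{t\ge0}(t+1)|w(t)|^2\vartheta^{2t}\ge c^rN^2\Lambda_0^2 .$$
Put $\sigma=N^{-1/2}\|h\|_{[0,N/2]}$. We have $\mathcal W(\zeta)^2=n\sum_{t\ge0}h(t)\vartheta^t\zeta^t$. By (15) and the inequality $(1+x)^2\le4e^{x/2}$ for $x\ge0$,
$$\|\mathcal W\|_\infty^2\le C^rn\sigma\sum_{t\ge0}(1+t/N)^{2r}e^{-rt/N}\le C^rnN\sigma .$$
Therefore $\sigma\ge c^rR\Lambda_0^2$.

Since $\hat F_N\ge\frac12$ on $[0,N/2]$, we have $\mathcal E_2(h)\ge c\sigma$. The matrix $T^N(h)$ has rank at most $2r$, so (6) and (15) give
$$\mathcal E_1(h)\le\|T^N(h)\|_{S_1}\le\sqrt{2r}\max_{|t|\le N}|h(t)|\le C^r\sigma .$$
Hence $\mathcal E_\infty(h)\ge\mathcal E_2(h)^2/\mathcal E_1(h)\ge c^r\sigma$. In both cases $\mathcal E_p(h)\ge c^rR\Lambda_0^2$.

For small $\rho$, this bound and (17) hold for $\hat\mu_1-\hat\mu_0$ up to a factor of $2$. Multiply both measures by $c^r\varepsilon$ and apply the two-point argument of Section 5. ∎

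## 8. Positions and amplitudes

We prove Theorem 4. Run (2) with $p=\infty$ and $N=\lceil C_1/\Delta\rceil$, where $C_1=C_1(d)$ is large. At bandwidth $N$ the sources are well separated.

Write $\phi_x=\phi_x^N$, $\Phi=[\phi_x]_{x\in S}$, $D=\operatorname{diag}(a_x)$ and $G=T^N(g)$. By (12) and Lemma 5,
$$\|G-\Phi D\Phi^*\|\le\eta_0:=C^r(n\Delta)^{-(2r-1)}\varepsilon .$$
Put $\theta_x=\eta_0/|a_x|$ and $\theta=\max_x\theta_x$. By choosing $C_*$ large, we can make $\theta$ smaller than any prescribed constant. By (9), the singular values of $\Phi$ lie in $[c,C]$. This remains true if each point is moved by at most $\Delta/4$.

**The noiseless landscape.** Let $P$ project onto the range of $\Phi$. We claim that
$$\|(I-P)\phi_\xi\|\ge c\min\{1,N\operatorname{dist}(\xi,S)\}. \tag{18}$$
Let $\rho=\min\{1/N,\operatorname{dist}(\xi,S)\}>0$, let $L=\lceil2\kappa_d/\rho\rceil$, and let $v\in e_\xi+V(S)$. The set $S\cup\{\xi\}$ is $\rho$-separated and belongs to $\mathcal R(N,2,2\kappa_d)$. So (9) and Proposition 7 give
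$$cL^d\le\|v\|_{Q_L}^2\le C(L/N)^{d+2}\|v\|_{Q_N}^2 .$$
Thus $N^{-d/2}\|v\|_{Q_N}\ge cN\rho$, which is (18).

**The noisy landscape.** Let $\tilde P$ project onto the span of the top $k$ left singular vectors of $G$. Put $U(\xi)=\|(I-\tilde P)\phi_\xi\|$. Since $\|(I-\tilde P)G\|\le\eta_0$, we have $\|(I-\tilde P)\Phi D\|\le C\eta_0$. It follows that $U(x)\le C\theta_x$ for $x\in S$. The two projections have equal rank, so also
$$\|P-\tilde P\|=\|(I-\tilde P)P\|\le C\theta .$$

For $x\in S$ we have $\|\phi_\xi-\phi_x\|\le CN|\xi-x|$ and
$$(I-\tilde P)\phi_\xi=(I-P)\phi_\xi+(P-\tilde P)(\phi_\xi-\phi_x)+(I-\tilde P)\phi_x .$$
For small $\theta$, (18) therefore gives
$$cN|\xi-x|-C\theta_x\le U(\xi)\le CN|\xi-x|+C\theta_x\qquad(|\xi-x|\le1/N). \tag{19}$$
By (18) and the bound on $\|P-\tilde P\|$, there is also a constant $c_0>0$ with $U(\xi)\ge c_0$ whenever $\operatorname{dist}(\xi,S)\ge1/N$.

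**Positions.** Let $c_1$ be a small constant, and evaluate $U$ on a $(c_1/N)$-net of $\mathbb T^d$. The points with $U<c_0$ fall into exactly $k$ well-separated groups, one within $1/N$ of each source.

Pick $\xi_0$ in the group of $x$. Given $\xi_l$, take a $(c_12^{-l}/N)$-net of the cube of radius $2^{-l}/N$ about $\xi_l$, and let $\xi_{l+1}$ minimize $U$ on it. Each net has a bounded number of points. If $N|\xi_l-x|\le2^{-l}$, then $U(\xi_{l+1})<c_0$, and (19) gives
$$N|\xi_{l+1}-x|\le C(c_12^{-l}+\theta_x).$$
For small $c_1$ this is at most $2^{-l-1}$, as long as $2^{-l}\ge4C\theta_x$. From the first $l$ at which this condition fails, the remaining steps move the point by at most $2^{1-l}/N$ in total.

Since $1/\theta_x\le C(1+\|G\|/\varepsilon)$, after $O(\log(2+\|G\|/\varepsilon))$ steps we have a point $\tilde x$ with
$$N|\tilde x-x|\le C\eta_0/|a_x| .$$

**Amplitudes.** Let $\Phi(\tau)$ have columns $\phi_{x+\tau(\tilde x-x)}$ for $0\le\tau\le1$, and put $\tilde\Phi=\Phi(1)$. Then
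$$\Phi'(\tau)D=\sum_{j=1}^d\operatorname{diag}(-2\pi\mathrm i\,t_j)_{t\in Q_N}\ \Phi(\tau)\ \operatorname{diag}\big(a_x(\tilde x-x)_j\big)_{x\in S}$$
has norm at most $C\eta_0$. Hence $\|(\tilde\Phi-\Phi)D\|\le C\eta_0$, and the same holds with $D^*$ in place of $D$. It follows that $\|G-\tilde\Phi D\tilde\Phi^*\|\le C\eta_0$. With $\tilde\Phi^+$ the pseudoinverse,
$$\|\tilde\Phi^+G(\tilde\Phi^+)^*-D\|\le C\eta_0 .$$
Take the $\tilde a_x$ to be the diagonal entries of $\tilde\Phi^+G(\tilde\Phi^+)^*$. Enlarging $C_*$ completes the proof. ∎

## 9. Limitations

A logarithmic gap remains when $p=r=1$. For $d\ge2$ we have not determined the sharp density constant, the sharp $L^1$ rate, or the optimal error at each support. Program (2) has polynomial size but is large, and we make no claim about its speed in practice.
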